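\documentclass[letterpaper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mathrsfs}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[teo]{Question}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Db}{\mathrm{D}^b}
\newcommand{\Knum}{K_{\mathrm{num}}}
\renewcommand{\O}{\mathscr{O}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\HOM}{\mathcal{H}\kern -.5pt om}
\newcommand{\END}{\mathcal{E}\kern -.5pt nd}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
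\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\qgr}{qgr}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Mutations and stability conditions on Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Bondal--Polishchuk conjecture on the transitivity of mutations fails for Fano manifolds of every dimension at least five, even up to autoequivalences. The smallest example is a $\P^2$-bundle over $\P^3$. We also exhibit Fano manifolds of every dimension at least four whose space of Bridgeland stability conditions is disconnected.

On the noncommutative side, we prove that the Sklyanin deformations of $\P^3$ carry infinitely many braid orbits of geometric exceptional collections, although $\P^3$ itself carries only one.
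\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $X$ be a smooth, complex projective variety. Mutations and shifts define an action of $\Z^r \rtimes \mathrm{Br}_r$ on the full exceptional collections of length $r$ in $\Db(X)$. Bondal and Polishchuk conjectured that this action is transitive, in any triangulated category \cite[Conjecture 2.2]{BP93}. The main evidence comes from Fano manifolds.

\begin{teo}[Kuleshov--Orlov \cite{KO94}, Nordskova--Van den Bergh \cite{NVdB24}] \label{teo:known}
Let $X$ be a del Pezzo surface or a Fano threefold of Picard rank one. Then any two full exceptional collections in $\Db(X)$ are related by mutations and shifts.
\end{teo}

Every full exceptional collection gives points of Bridgeland's manifold $\Stab(X)$, so the conjecture has a counterpart about the topology of this space. We are interested in the following two problems.

\begin{question} \label{question:main}
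Let $X$ be a Fano manifold.
\begin{enumerate}
\item Are any two full exceptional collections in $\Db(X)$ related by mutations and shifts, at least after applying an autoequivalence?
\item Is $\Stab(X)$ connected?
\end{enumerate}
\end{question}

Outside of the Fano setting there are counterexamples. Chang, Haiden and Schroll \cite{CHS25} disproved the Bondal--Polishchuk conjecture for certain gentle algebras. Nordskova \cite{Nor26} found the first counterexample on a smooth projective variety, a weak Fano threefold. She also proved that the stability manifolds of this threefold and of a very general quintic are disconnected. Ouchi and Yoshida \cite{OY26} extended her results to further Calabi--Yau and weak Fano varieties.

The arguments of \cite{Nor26, OY26} apply a spherical twist of $\Db(X)$ to a standard collection or stability condition. They do not address Question \ref{question:main}, since a Fano manifold has no spherical objects and only standard autoequivalences \cite{BO01}. Our main result answers both parts of the question in the negative.

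\begin{teo} \label{teo:fano}
\begin{enumerate}
\item For every $d \geq 5$ there is a Fano manifold $X$ of dimension $d$ with the following properties. It has a full exceptional collection of line bundles. It has another full exceptional collection that cannot be obtained from any collection of line bundles by mutations, shifts and autoequivalences. Moreover, the autoequivalences of $\Db(X)$ do not act transitively on the connected components of $\Stab(X)$.

For $d=5$ one can take the divisor in $\P^3 \times \P^3$ given by
\begin{equation} \label{eq:fivefold}
t_0z_0z_1 + t_1z_2^2 + t_2z_3^2 + t_3(z_2z_3+z_0^2+z_1^2)=0.
\end{equation}

\item There is a Fano fourfold $M$ such that $\Stab(M)$ is disconnected. It is the blow-up of $\Gr(2,4)$ along an Enriques surface.
\end{enumerate}
\end{teo}

We do not settle Question \ref{question:main}(1) in dimensions three and four, nor Question \ref{question:main}(2) in dimension below four. We also do not know whether the examples above have infinitely many orbits or components.

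Bondal and Polishchuk paid special attention to \emph{geometric} collections: those whose helix $(E_i)_{i \in \Z}$ satisfies $\Ext^k(E_i,E_j)=0$ for $i \leq j$ and $k \neq 0$. The model is Beilinson's collection on projective space. Our second result shows that transitivity fails already among geometric collections of length four.

Fix $\alpha_1, \alpha_2, \alpha_3 \in \C \setminus \{0, \pm 1\}$ with $\alpha_1+\alpha_2+\alpha_3+\alpha_1\alpha_2\alpha_3=0$. The \emph{Sklyanin algebra} is the quotient of $\C\langle x_0, x_1, x_2, x_3\rangle$ by the six relations
\begin{equation} \label{eq:sklyanin}
\begin{aligned}
r_i &= x_0x_i-x_ix_0-\alpha_i(x_jx_k+x_kx_j), \\
s_i &= x_0x_i+x_ix_0-(x_jx_k-x_kx_j),
\end{aligned}
\end{equation}
where $(i,j,k)$ runs over the cyclic permutations of $(1,2,3)$.

\begin{teo} \label{teo:sklyanin}
Let $A$ be a Sklyanin algebra. The geometric full exceptional collections of $\Db(\qgr A)$ fall into infinitely many orbits under mutations and shifts. The stability manifold of $\Db(\qgr A)$ has infinitely many connected components.
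\end{teo}

If we rescale $x_0$ by $\hbar$ and let the $\alpha_i$ tend to zero like $\hbar^2$, the relations \eqref{eq:sklyanin} tend to those of the polynomial ring. Thus Theorem \ref{teo:known} for $\P^3$ fails on arbitrarily small noncommutative deformations.

Here is how the proofs relate to earlier ones. We separate orbits by Nordskova's principle: a numerically trivial symmetry that fixes a collection, or a stability condition, fixes its whole orbit, or its whole component. As in \cite{OY26}, the symmetry is allowed to be semilinear. Unlike those papers, we twist only part of a collection, along an object that is spherical in the subcategory generated by that part. Objects that are spherical only in a subcategory were studied in \cite{HKP16}.

The task is then to find such objects, on a Fano manifold, that are moved by a numerically trivial symmetry. Our source for them is that a rigid point of a noncommutative $\P^3$ is automatically $3$-spherical (Lemma \ref{lemma:point}). Both manifolds of Theorem \ref{teo:fano} contain the noncommutative $\P^3$ attached to a web of quadrics, by Kuznetsov's work \cite{Kuz08a, Kuz14}. A quadric of rank two in the web gives two rigid points, one for each of its planes, and the symmetry exchanges them.

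\subsection{Structure of the paper}

Section \ref{sec:prelim} collects the background. In Section \ref{sec:twist} we prove a criterion for non-transitivity and disconnectedness, and we deduce Theorem \ref{teo:sklyanin} in Subsection \ref{subsec:sklyanin}. The two parts of Theorem \ref{teo:fano} are proved in Sections \ref{sec:five} and \ref{sec:four}.

\subsection{Conventions}

The base field is $\C$. Each triangulated category below is an admissible subcategory of the bounded derived category of a smooth projective variety, or of a finite-dimensional algebra of finite global dimension. In a semiorthogonal decomposition $\langle \D_1, \D_2\rangle$ we have $\Hom(\D_2, \D_1)=0$. Stability conditions are numerical, and satisfy the support property with respect to the full numerical Grothendieck group $\Knum$. We write $\P(V)$ for the space of lines in $V$.

\section{Preliminaries} \label{sec:prelim}

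\subsection{Mutations and spherical twists}

The left mutation of an exceptional pair $(E,F)$ is $(L_EF, E)$, where $L_EF$ is the cone of $\RHom(E,F) \otimes E \to F$. Right mutation is the inverse operation. Admissible subcategories can be mutated as well, and this does not change them up to equivalence. If $\Db(X)=\langle \D_1, \D_2\rangle$, then
\begin{equation} \label{eq:rotate}
\Db(X) = \langle \D_2, \D_1 \otimes \omega_X^{-1}\rangle = \langle \D_2 \otimes \omega_X, \D_1\rangle.
\end{equation}

An object $P$ of a category $\A$ is \emph{$3$-spherical in $\A$} if $\RHom(P,P)=\C \oplus \C[-3]$ and the Serre functor of $\A$ sends $P$ to $P[3]$. In that case the triangle
\[ \RHom(P,F) \otimes P \to F \to T_PF \]
defines an autoequivalence $T_P$ of $\A$, and $T_PP \cong P[-2]$ \cite{ST01}.

\subsection{Split stability conditions}

The space $\Stab(\D)$ is Hausdorff, and the central charge is a local homeomorphism $\Stab(\D) \to \Hom(\Knum(\D), \C)$ \cite{Bri07}. We need only the simplest case of the gluing construction of \cite{CP10}.

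\begin{lemma} \label{lemma:split}
Let $\D=\langle \CC, E_1, \dots, E_r\rangle$, where the $E_i$ are exceptional and $\CC$ is admissible, possibly zero. Let $\tau$ be a stability condition on $\CC$, with heart $\HH$. There are integers $n_i$ and a stability condition on $\D$ whose heart is the direct sum of categories
\[ \HH \oplus \mathrm{add}(E_1[n_1]) \oplus \dots \oplus \mathrm{add}(E_r[n_r]), \]
and whose central charge extends that of $\tau$ and equals $-1$ on each $E_i[n_i]$.
\end{lemma}

\begin{proof}
The functor $\Hom(-,E_i)$ on $\CC$ is representable, and the t-structure is bounded. Hence $\Hom(\HH, E_i[m])=0$ for $m \ll 0$. Choose the $n_i$ successively so that $\Ext^{\leq 1}(F, E_i[n_i])=0$ whenever $F \in \HH$ or $F=E_j[n_j]$ with $j<i$.

By \cite[Lemma 2.1]{CP10}, the extension closure of $\HH$ and the $E_i[n_i]$ is the heart of a bounded t-structure. There are no morphisms or extensions between different pieces, so this heart is their direct sum. Its semistable objects are the direct sums of semistable objects of the pieces, all of one phase. The Harder--Narasimhan and support properties follow from those of $\tau$, as $\Knum(\D)=\Knum(\CC) \oplus \Z^r$.
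\end{proof}

We call such a stability condition \emph{split} with respect to $\tau$ and $(E_1, \dots, E_r)$.

\subsection{Quantum projective spaces} \label{subsec:quantum}

By a \emph{quantum $\P^3$} we mean a noetherian Artin--Schelter regular algebra $A$ of dimension four, generated in degree one, with Hilbert series $(1-t)^{-4}$. Sklyanin algebras are examples \cite{SS92}. Let $\qgr A$ be the category of finitely generated graded right modules modulo finite-dimensional ones, and let $\O(k)$ be the image of $A(k)$. We use the following facts from \cite{AZ94}, \cite[Appendix A]{dNVdB04} and \cite{MM11}.

\begin{enumerate}[label=(Q\arabic*)]
\item We have $\RHom(\O(k), \O(k+j))=A_j$ for $j>-4$. For a finitely generated graded module $N$, we have $\RHom(\O(-k), N)=N_k$ for $k \gg 0$.
\item Any four consecutive objects $\O(k), \dots, \O(k+3)$ form a full strong exceptional collection of $\Db(\qgr A)$.
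\item The Serre functor is $\nu[3]$, where $\nu$ is an autoequivalence of $\qgr A$ with $\nu\O(k) \cong \O(k-4)$.
\end{enumerate}
In particular the collections in (Q2) are geometric, with helix $(\O(k))_{k \in \Z}$.

\section{Twisting inside a subcategory} \label{sec:twist}

\subsection{Symmetries}

A \emph{symmetry} of $\D$ is an exact self-equivalence $\gamma$, either $\C$-linear or antilinear, that acts trivially on $\Knum(\D)$. It \emph{fixes} a collection if $\gamma E \cong E$ for every member $E$. It acts on $\Stab(\D)$ by $(Z, \mathcal{P}) \mapsto (Z, \gamma\mathcal{P})$.

\begin{lemma}[cf. \cite{Nor26, OY26}] \label{lemma:symmetry}
Let $\gamma$ be a symmetry of $\D$.
\begin{enumerate}
\item If $\gamma$ fixes an exceptional collection, then it fixes all its mutations and shifts.
\item The fixed locus of $\gamma$ in $\Stab(\D)$ is a union of connected components.
\item In the situation of Lemma \ref{lemma:split}, assume that $\gamma$ preserves $\CC$ and fixes $\tau$. Then $\gamma$ fixes a split stability condition if and only if it fixes $(E_1, \dots, E_r)$.
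\end{enumerate}
\end{lemma}

\begin{proof}
The first part holds because mutations commute with $\gamma$. For the second one, $\gamma$ is a homeomorphism of a Hausdorff space that commutes with a local homeomorphism to $\Hom(\Knum(\D), \C)$. Its fixed locus is therefore closed and open.

In the third part, the ``if'' direction is clear. Conversely, suppose that $\gamma$ preserves the heart. Then $\gamma E_i[n_i] \cong F \oplus \bigoplus_j E_j[n_j]^{\oplus m_j}$ with $F \in \HH$. Comparing numerical classes gives $m_j=\delta_{ij}$ and $[F]=0$. Thus $Z(F)=0$, and so $F=0$.
\end{proof}

\subsection{Criterion for non-transitivity}

\begin{prop} \label{prop:criterion}
Let $\D=\langle \CC, E_1, \dots, E_r\rangle$ be as in Lemma \ref{lemma:split}. Let $\gamma$ be a symmetry that fixes each $E_i$, preserves $\CC$, and fixes some $\tau \in \Stab(\CC)$. Put $\A=\langle E_1, \dots, E_s\rangle$ for some $s \leq r$. Assume that $P$ is $3$-spherical in $\A$, and that
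\begin{equation} \label{eq:hypotheses}
\RHom(E_1,P)=\C, \qquad \Ext^{\leq 0}(P, \gamma P)=0.
\end{equation}
Consider the exceptional collections
\[ \E_n=(T_P^nE_1, \dots, T_P^nE_s, E_{s+1}, \dots, E_r), \qquad n \in \Z. \]
\begin{enumerate}
\item For $n \geq 1$, the collection $\E_n$ is not fixed by $\gamma$. Hence it is not obtained from $\E_0$ by mutations and shifts.
\item The symmetry $\gamma$ fixes some, but not all, points of $\Stab(\D)$. Hence $\Stab(\D)$ is disconnected.
\item If $\A=\D$, then the $\E_n$ lie in pairwise distinct orbits, and $\Stab(\D)$ has infinitely many components.
\end{enumerate}
\end{prop}

\begin{proof}
Write $E=E_1$ and $T=T_P$. As $T$ is an autoequivalence of $\A$, each $\E_n$ is exceptional and generates the same subcategory as $\E_0$.

Serre duality in $\A$ gives $\RHom(P,E)=\C[-3]$, so there is a triangle $E \to TE \to P[-2]$. Applying $T^i$ yields triangles $T^iE \to T^{i+1}E \to P[-2-2i]$. For $n \geq 1$, their composition is a triangle
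\[ E \xrightarrow{u} T^nE \to C, \]
where $C$ has a filtration with factors $P[-2], P[-4], \dots, P[-2n]$. By \eqref{eq:hypotheses}, the complex $\RHom(E,C)$ sits in degrees at least two. Hence $u \neq 0$ and $\Hom(E,T^nE)=\C u$.

Suppose that $\gamma T^nE \cong T^nE$. Since also $\gamma E \cong E$, the morphism $\gamma(u)$ is identified with a non-zero multiple of $u$. It follows that $\gamma C \cong C$. Now $P$ has no negative self-extensions, so the filtration gives $\Hom(P[-2], C)=\C$. On the other hand, \eqref{eq:hypotheses} gives $\Hom(P[-2], \gamma C)=0$. This contradiction, together with Lemma \ref{lemma:symmetry}(1), proves the first part.

For the second part, take split stability conditions for $(\tau, \E_0)$ and $(\tau, \E_1)$. By Lemma \ref{lemma:symmetry}(3), only the former is fixed. They lie in different components by Lemma \ref{lemma:symmetry}(2).

Finally, let $\A=\D$ and $a<b$. If $\E_a$ and $\E_b$ were in the same orbit, then applying $T^{-a}$ would put $\E_0$ and $\E_{b-a}$ in the same orbit. This is impossible by the first part. Likewise, let $\sigma$ be split for $\E_0$, so that $T^n\sigma$ is split for $\E_n$. If $T^a\sigma$ and $T^b\sigma$ were in the same component, then so would be $\sigma$ and $T^{b-a}\sigma$. But $\gamma$ fixes only the first of these.
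\end{proof}

\subsection{Rigid points}

Let $A$ be a quantum $\P^3$. Put $V=A_1$, and let $R \subset V \otimes V$ be the kernel of the multiplication. A \emph{point module} is a graded module $P=\bigoplus_{n \geq 0} \C e_n$ such that $e_nv=f_n(v)e_{n+1}$ for $v \in V$, where the $f_n \in V^\vee$ are non-zero. It is a simple object of $\qgr A$, with endomorphism ring $\C$. Two point modules are isomorphic in $\qgr A$ exactly when their forms $f_n$ are proportional for all $n \gg 0$.

\begin{lemma} \label{lemma:point}
Let $P$ be a point module. Assume that for all $n$ and all $u,u' \in V^\vee$,
\begin{equation} \label{eq:rigid}
(u \otimes f_{n+1}+f_n \otimes u')|_R=0 \quad \Longrightarrow \quad u \in \C f_n.
\end{equation}
Then $P$ is $3$-spherical in $\Db(\qgr A)$, and $\RHom(\O(k),P)=\C$ for all $k$.
\end{lemma}

\begin{proof}
A self-extension of $P$ in $\qgr A$ comes from a self-extension of some tail $P_{\geq m}$. The latter has a basis $e_n, e_n'$, for $n \geq m$, with
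\[ e_n'v=f_n(v)e_{n+1}', \qquad e_nv=f_n(v)e_{n+1}+u_n(v)e_{n+1}'. \]
As $R$ acts by zero, the tensor $u_n \otimes f_{n+1}+f_n \otimes u_{n+1}$ vanishes on $R$. By \eqref{eq:rigid}, each $u_n$ is a multiple of $f_n$. Then $e_m$ generates a point module, which splits the extension. Thus $\Ext^1(P,P)=0$.

For $m \gg 0$, take a minimal free resolution of $P_{\geq m}$. It is finite, and each of its summands $\O(-k)$ has $\chi(\O(-k),P)=1$ by (Q1). The alternating sum of the ranks is zero, because the Hilbert series of $P$ has a pole of order less than four at $t=1$. Hence $\chi(P,P)=0$.

By (Q3) we have $\Ext^{>3}(P,P)=0$ and $\Ext^3(P,P)=\Hom(P,\nu P)^\vee$. Therefore
\[ \dim \Hom(P, \nu P)=1+\dim \Ext^2(P,P). \]
Both $P$ and $\nu P$ are simple. It follows that $\nu P \cong P$ and $\Ext^2(P,P)=0$, so $P$ is $3$-spherical. Moreover $\RHom(\O(k),P) \cong \RHom(\O(k-4),P)$ for all $k$, and the last claim follows from (Q1).
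\end{proof}

\subsection{Proof of Theorem \ref*{teo:sklyanin}} \label{subsec:sklyanin}

None of the relations \eqref{eq:sklyanin} involves $x_0^2$. Hence $P=A/(x_1,x_2,x_3)=\C[x_0]$ is a point module, with $f_n=x_0^\vee$ for all $n$. It is one of the four isolated points found in \cite{SS92}. The tensor $u \otimes x_0^\vee+x_0^\vee \otimes u'$ takes the value $u'(x_i)-u(x_i)$ on $r_i$, and the value $u'(x_i)+u(x_i)$ on $s_i$. If it vanishes on $R$, then $u(x_i)=0$ for $i=1,2,3$. So Lemma \ref{lemma:point} applies.

The symmetry is one of the well-known Heisenberg automorphisms of $A$. Choose $c,d$ with $c^2=\alpha_2$ and $d^2=-\alpha_3$, and put $a=-cd$. The substitution
\[ x_0 \mapsto ax_1, \qquad x_1 \mapsto x_0, \qquad x_2 \mapsto cx_3, \qquad x_3 \mapsto dx_2 \]
acts on the relations by
\[ r_1 \mapsto -ar_1, \quad s_1 \mapsto as_1, \quad r_2 \mapsto acs_2, \quad s_2 \mapsto dr_2, \quad r_3 \mapsto -ads_3, \quad s_3 \mapsto -cr_3. \]
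It is thus an automorphism of $A$. Twisting modules by it gives an autoequivalence $\gamma$ that fixes every $\O(k)$, and so is a symmetry by (Q2).

The point module $\gamma P$ is annihilated by $x_0$. Hence $P$ and $\gamma P$ are non-isomorphic simple objects, and \eqref{eq:hypotheses} holds. We conclude by Proposition \ref{prop:criterion}(3), applied to $(\O, \O(1), \O(2), \O(3))$ with $\CC=0$. Each $\E_n$ is geometric, being the image of a geometric collection under an autoequivalence. \qed

\section{Proof of Theorem \ref*{teo:fano}: Dimension at least five} \label{sec:five}

Let $X \subset \P^3_t \times \P^3_z$ be the divisor \eqref{eq:fivefold}. Its four quadrics have no common zero. Hence $X \to \P^3_z$ is a $\P^2$-bundle, with relative hyperplane bundle $\O(1,0)$. In particular $X$ is smooth, and it is Fano since $\omega_X^{-1}=\O(3,2)$. The other projection $p\colon X \to \P^3_t$ is a flat family of quadric surfaces.

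\subsection{The subcategory}

By Orlov's projective bundle formula \cite{Orl92} and Beilinson's theorem, $X$ has the full exceptional collection
\[ \O(0,-2), \dots, \O(0,1); \quad \O(1,-1), \dots, \O(1,2); \quad \O(2,-1), \dots, \O(2,2). \]
Using \eqref{eq:rotate}, we move the first two members to the end, where they become $\O(3,0)$ and $\O(3,1)$. The new collection contains the eight bundles
\begin{equation} \label{eq:eight}
\O(a,b), \qquad 0 \leq a \leq 3, \quad 0 \leq b \leq 1.
\end{equation}
They generate a subcategory $\B$ that contains $p^\ast\Db(\P^3_t) \otimes \O(0,b)$ for $b=0,1$.

Now mutate the other four members, in order, to the left past the bundles \eqref{eq:eight} that precede them. The result is a full exceptional collection $(E_1, \dots, E_{12})$ whose last eight members are the bundles \eqref{eq:eight}. Thus
\[ \A:=\langle E_1, E_2, E_3, E_4\rangle=\{F : \RHom(B,F)=0 \text{ for all } B \in \B\}. \]
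This is the Clifford component of $p$ in the sense of \cite{Kuz08a}, although we will not need this. By construction there is a morphism $\O(1,-1) \to E_1$ whose cone lies in $\B$.

Let $\gamma$ be the pullback by the involution of $X$ that exchanges $z_0$ and $z_1$. It fixes every $\O(a,b)$. Hence it is a symmetry, and it fixes each $E_i$.

\subsection{The spherical object}

The fiber of $p$ over $[1:0:0:0]$ is $Y=\Pi \cup \Pi'$, where $\Pi$ is the plane $z_0=0$ and $\Pi'$ is the plane $z_1=0$.

\begin{lemma} \label{lemma:plane}
The sheaf $P=\O_\Pi(-1)$ lies in $\A$, is $3$-spherical in $\A$, and satisfies \eqref{eq:hypotheses}.
\end{lemma}

\begin{proof}
We have $\RHom(\O(a,b),P)=R\Gamma(\P^2, \O(-1-b))$. This vanishes for $b=0,1$, so $P \in \A$. It also shows that $\RHom(E_1,P)=\RHom(\O(1,-1),P)=\C$. The sheaves $P$ and $\gamma P=\O_{\Pi'}(-1)$ are line bundles on different planes, so $\Ext^{\leq 0}(P, \gamma P)=0$.

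Let $F \in \A$. As $p$ is flat, $\O_Y$ and $\O_Y(1)$ lie in $\B$. Since $\omega_X|_Y=\O_Y(-2)$, Serre duality on $X$ gives
\[ \RHom(F, \O_Y(-2))=\RHom(F, \O_Y(-1))=0. \]
Apply $\RHom(F,-)$ to the exact sequence
\[ 0 \to \O_\Pi(-3) \xrightarrow{z_1} \O_Y(-2) \xrightarrow{z_0} \O_Y(-1) \to \O_\Pi(-1) \to 0, \]
whose first term is $P \otimes \omega_X$. We get isomorphisms, natural in $F$,
\[ \Hom(F,P[3]) \cong \Hom(F, P \otimes \omega_X[5]) \cong \Hom(P,F)^\vee. \]
So the Serre functor of $\A$ sends $P$ to $P[3]$. In particular $\Ext^i(P,P)$ is dual to $\Ext^{3-i}(P,P)$, and it only remains to check that $\Ext^1(P,P)=0$.

As $H^1(\O_\Pi)=0$, this group embeds into $H^0(N_{\Pi/X})$. Differentiating \eqref{eq:fivefold} identifies the normal bundle with the kernel of
\[ (z_2^2,\ z_3^2,\ z_2z_3+z_1^2,\ z_1)\colon \O_\Pi^{\oplus 3} \oplus \O_\Pi(1) \to \O_\Pi(2). \]
The first three entries are linearly independent modulo $z_1$. Hence this map is injective on global sections, and $H^0(N_{\Pi/X})=0$.
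\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{teo:fano}(1)]
By Lemma \ref{lemma:plane} and Proposition \ref{prop:criterion}, $X$ has a full exceptional collection $(F_1, \dots, F_{12})$ with $\gamma F_1 \not\cong F_1$. Put $k=d-5$ and $X'=X \times \P^k$. The objects $F_i \boxtimes \O(j)$, for $0 \leq j \leq k$, form a full exceptional collection $\mathbb{F}$ on $X'$. Restricting to a copy of $X$ shows that $\gamma \times \mathrm{id}$ does not fix $\mathbb{F}$. The manifold $X'$ also has a full exceptional collection of line bundles.

Let $\Gamma=\Aut(X')$. This group permutes the primitive generators of the nef cone, which are the pullbacks of the hyperplane classes. It preserves their coefficients in $-K_{X'}$ and their Iitaka dimensions. These pairs are $(3,3)$, $(2,3)$ and, if $k>0$, also $(k+1,k)$. They are distinct, so $\Gamma$ acts trivially on $\Pic(X')$. Hence $\Gamma$ acts on $\Db(X')$ by symmetries.

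Every autoequivalence of $\Db(X')$ is composed of an automorphism, a twist by a line bundle and a shift \cite{BO01}. It therefore normalizes the action of $\Gamma$. Consequently, the class of $\Gamma$-fixed collections is stable under autoequivalences, as well as under mutations and shifts. This class contains all collections of line bundles, and it does not contain $\mathbb{F}$.

In the same way, $\Stab(X')^\Gamma$ is stable under autoequivalences. It is a union of components by Lemma \ref{lemma:symmetry}(2). By Lemma \ref{lemma:symmetry}(3), it contains the split stability conditions of a collection of line bundles, but not those of $\mathbb{F}$.
\end{proof}

\section{Proof of Theorem \ref*{teo:fano}: Dimension four} \label{sec:four}

Let $V=\C^4$, and let $W \subset \Sym^2V^\vee$ be a four-dimensional space of quadrics. Put $G=\Gr(2,V)$, with tautological sequence $0 \to U \to V \otimes \O \to Q \to 0$. Consider the scheme of lines
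\[ M=\{(q,\ell) \in \P(W) \times G : q|_\ell=0\}, \qquad \rho\colon M \to \P(W), \qquad \pi\colon M \to G. \]
We write $h$ and $H$ for the hyperplane classes of $\P(W)$ and $G$, so that $M$ is the zero locus of a section of $\Sym^2U^\vee(h)$.

For $W$ in a dense Zariski open set the following holds; see \cite{Cos83, IK15}.
\begin{enumerate}[label=(W\arabic*)]
\item The web $W$ has no base points, and $\pi$ is the blow-up of $G$ along a smooth Enriques surface $S$, the \emph{Reye congruence} of $W$.
\end{enumerate}
In this case adjunction gives $-K_M=h+H$, and $M$ is a Fano fourfold.

\subsection{Choice of the web}

The tangent space to the locus of rank two quadrics at $ff'$ is $fV^\vee+f'V^\vee$, the space of quadrics containing the line $f=f'=0$. We say that $ff' \in W$ is \emph{transverse} if this space meets $W$ only in $\C ff'$. Equivalently, $W$ restricts onto the space of quadrics on that line.

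\begin{lemma} \label{lemma:web}
There is a web $W$ defined over $\R$ that satisfies \textup{(W1)} and:
\begin{enumerate}[label=\textup{(W\arabic*)}, start=2]
\item $\P(W)$ contains ten real, transverse quadrics $q_1, \dots, q_{10}$ of rank two, and $q_1=f\bar f$ for a linear form $f$ not proportional to $\bar f$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take real linear forms $\ell_1, \dots, \ell_5$, any four of which are independent. Take non-zero real numbers $c_i$ with $c_1<0<c_2$, and let
\[ W_0=\Big\{ \sum a_i\ell_i^2 : \sum c_ia_i=0 \Big\}. \]
It contains the ten quadrics $c_j\ell_i^2-c_i\ell_j^2$, for $i<j$. On the line $\ell_i=\ell_j=0$ the other three forms are pairwise independent, so their squares span all quadrics. Hence the ten quadrics are transverse. The one with $(i,j)=(1,2)$ is positive semidefinite, so it has the form $f\bar f$.

By the implicit function theorem, (W2) holds for all real webs near $W_0$. These webs are Zariski dense, so one of them satisfies (W1).
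\end{proof}

From now on we fix such a web. Complex conjugation gives an antilinear self-equivalence $\gamma$ of $\Db(M)$.

\begin{lemma} \label{lemma:conjugation}
The equivalence $\gamma$ is a symmetry.
\end{lemma}

\begin{proof}
It suffices to show that conjugation acts trivially on rational cycles modulo numerical equivalence. Divisors are spanned by the real classes $h$ and $H$, and the case of curves follows by duality.

By the blow-up formula, the space of classes of surfaces is the orthogonal sum of $H^4(G, \mathbb{Q})$ and of $H^2(S, \mathbb{Q})$ with its form negated. It has signature $(2,0)+(9,1)=(11,1)$. The classes $h^2$ and $hH$ span a hyperbolic plane, since $h^4=0$ and $h^3H>0$. Their orthogonal complement is thus positive definite of rank ten.

The ten surfaces $\rho^{-1}(q_i)_{\mathrm{red}}$ lie in this complement. They are pairwise disjoint and numerically non-zero, so they form a basis of it. Each of them is defined over $\R$, which proves the claim.
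\end{proof}

\subsection{The Clifford algebra}

Let $A$ be the graded algebra generated by $V$ in degree one and by a central copy of $W^\vee$ in degree two, subject to $v^2=\mathrm{ev}_v \in W^\vee$ for $v \in V$. As a module over $\Sym W^\vee$ it is $\bigwedge V \otimes \Sym W^\vee$. Since $W$ has no base points, $A$ is a quantum $\P^3$ \cite{AL85, LB95}. Its space of quadratic relations $R$ is the annihilator of $W$ in the symmetric tensors.

\begin{lemma} \label{lemma:cliffordpoint}
There is a point module $P$ over $A$ that satisfies \eqref{eq:rigid} and is not isomorphic in $\qgr A$ to its complex conjugate.
\end{lemma}

\begin{proof}
Let $f_n=f$ for $n$ even and $f_n=\bar f$ for $n$ odd. Let $w \in W^\vee$ act by $e_nw=w(q_1)e_{n+2}$. This defines a point module $P$. Its conjugate has the forms $f$ and $\bar f$ exchanged, so it is not isomorphic to $P$ in $\qgr A$.

If $u \otimes f_{n+1}+f_n \otimes u'$ vanishes on $R$, then the quadric $uf_{n+1}+f_nu'$ lies in $W$. By transversality it is a multiple of $f_nf_{n+1}$. Hence $f_n$ divides $u$.
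\end{proof}

Next we realize $\Db(\qgr A)$ inside $\Db(M)$. The construction and Lemma \ref{lemma:embedding} are due to Kuznetsov \cite{Kuz14}; we include a proof in the form that we need. The $\Sym W^\vee$-modules $\bigoplus_i A_{k+2i}$ define vector bundles
\[ B_k=\bigoplus_i \textstyle\bigwedge^{k-2i}V \otimes \O(i) \]
on $\P(W)$, with multiplications $B_j \otimes B_k \to B_{j+k}$. On $M$, put
\[ S_k=\coker(\rho^\ast B_{k-1} \otimes U \to \rho^\ast B_k). \]
As $U$ is isotropic, the usual filtration of a Clifford algebra induces a filtration of $S_k$ with factors $\bigwedge^{k-2i}Q \otimes \O(ih)$. Explicitly,
\begin{equation} \label{eq:spinors}
S_{k+2}=S_k(h), \qquad S_1=Q, \qquad 0 \to \O \to S_0 \to \O(H-h) \to 0.
\end{equation}

We will compute with the Koszul resolution of $\O_M$ on $\P(W) \times G$. Its term in degree $-i$ is $\O(-i) \boxtimes K_i$, where
\[ K_0=\O, \qquad K_1=\Sym^2U, \qquad K_2=\Sym^2U(-H), \qquad K_3=\O(-3H). \]
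Write $\END Q=\O \oplus \ad Q$.

\begin{lemma} \label{lemma:bott}
\begin{enumerate}
\item The only non-zero cohomology groups of the bundles $K_i$ and $K_i \otimes \ad Q$ on $G$ are
\[ H^0(K_0)=\C, \qquad H^1(K_1 \otimes \ad Q)=\C^6, \qquad H^2(K_2)=\C. \]
\item For $F=\O$ and $F=Q$, the bundles $F(-2H)$ and $F \otimes \Sym^2U(-2H)$ are acyclic.
\end{enumerate}
\end{lemma}

\begin{proof}
We use Bott's theorem, adding $(3,2,1,0)$ to the highest weights. The first two entries are $(3,2)$, $(3,0)$, $(2,-1)$, $(0,-1)$ for $K_0, \dots, K_3$. The last two entries are $(1,0)$, $(2,-1)$, $(1,-1)$ for $\O$, $\ad Q$, $Q$.

In the first part, the sequences without repetition are $(3,2,1,0)$, $(3,0,2,-1)$ and $(2,-1,1,0)$. They give the three groups listed. In the second part, the first two entries are $(1,0)$ or $(1,-2)$, so the entry $1$ is always repeated.
\end{proof}

\begin{lemma} \label{lemma:embedding}
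Left multiplication gives $\RHom(S_k,S_{k+j})=A_j$ for all $j>-4$.
\end{lemma}

\begin{proof}
We have $R\Gamma(\P(W), B_j)=A_j$ for $j>-4$. So it is enough to show that $B_j \to R\rho_\ast\HOM(S_k,S_{k+j})$ is an isomorphism for all $j$ and $k$. This is local on $\P(W)$. On the open set $\{q : q(v) \neq 0\}$, multiplication by $v \in V$ identifies $S_k$ with $S_{k+1}$ and $B_j$ with $B_{j+1}$. Hence we only need to treat the map
\[ \mu\colon B_0 \to R\rho_\ast\END Q. \]

By Lemma \ref{lemma:bott}(1), the target is a vector bundle, filtered with factors $\O$, $\O(-1)^{\oplus 6}$ and $\O(-2)$. It has the same rank and degree as $B_0$. Thus it suffices to prove that $\mu$ is injective.

Let $q$ be a smooth quadric in $W$. The fibers of $S_1$ over the lines in its two rulings are the two half-spin representations of the even Clifford algebra $\Cl_0(q) \cong M_2(\C) \times M_2(\C)$. Their sum is faithful. A local section of $\ker \mu$ therefore vanishes at every smooth quadric, so it is zero.
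\end{proof}

It follows that $(S_{-2}, S_{-1}, S_0, S_1)$ is a strong exceptional collection, with the same endomorphism algebra as $(\O(-2), \O(-1), \O, \O(1))$ in $\qgr A$. By (Q2) and tilting theory we get an equivalence
\begin{equation} \label{eq:equivalence}
\A:=\langle S_{-2}, S_{-1}, S_0, S_1\rangle \simeq \Db(\qgr A), \qquad S_{-2} \mapsto \O(-2).
\end{equation}
Both collections, and the identification of their algebras, are defined over $\R$. Hence \eqref{eq:equivalence} commutes with complex conjugation.

\subsection{The complement}

To apply Proposition \ref{prop:criterion}, we have to describe the rest of $\Db(M)$. The mutations below are in the spirit of \cite{IK15}.

\begin{lemma} \label{lemma:complement}
There is a semiorthogonal decomposition
\[ \Db(M)=\langle \CC, S_{-2}, S_{-1}, S_0, S_1, E_5, E_6\rangle, \]
where $E_5, E_6$ are exceptional objects fixed by $\gamma$, and where $\CC$ admits an equivalence with $\Db(S)$ that commutes with complex conjugation.
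\end{lemma}

\begin{proof}
The Grassmannian has the full exceptional collection
\[ (\O,\ Q,\ \O(H),\ Q(H),\ \O(2H),\ \O(3H)). \]
This is the collection of \cite{Kuz08b} for $\Gr(2,V^\vee) \cong G$. By the blow-up formula \cite{Orl92}, its pullback gives a decomposition $\Db(M)=\langle \CC, F_1, \dots, F_6\rangle$ with $\CC \simeq \Db(S)$.

Given any decomposition of this form, we can move $F_6$ to the front by \eqref{eq:rotate} and then mutate $\CC$ to the left. This replaces the collection by $(F_6(-H-h), F_1, \dots, F_5)$, and $\CC$ by an equivalent category. Doing so three times gives
\[ (Q(-h),\ \O(H-h),\ \O(2H-h),\ \O,\ Q,\ \O(H)). \]

The Koszul resolution shows that $R\pi_\ast\O(h)$ is the cone of $\Sym^2U \to W^\vee \otimes \O$. By Lemma \ref{lemma:bott} and the acyclicity of $\O(-H)$, we get
\begin{gather}
\RHom(\O(2H-h), \O)=\RHom(\O(2H-h), Q)=0, \label{eq:orthogonal} \\
\RHom(\O(H-h), \O)=\C[-1]. \label{eq:extension}
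\end{gather}
By \eqref{eq:orthogonal}, we can move $\O(2H-h)$ past $\O$ and $Q$ without changing any object. Moving the last two members to the front as before, we reach
\[ (\O(H-2h),\ \O(-h),\ Q(-h),\ \O(H-h),\ \O,\ Q). \]

The extension in \eqref{eq:spinors} does not split, since $S_0$ is exceptional. Together with \eqref{eq:extension}, this gives $L_{\O(H-h)}\O=S_0$. Twisting by $\O(-h)$ gives $L_{\O(H-2h)}\O(-h)=S_{-2}$. After these two mutations the collection is
\[ (S_{-2},\ \O(H-2h),\ S_{-1},\ S_0,\ \O(H-h),\ S_1). \]
Finally, mutate the two line bundles to the right end, and call the results $E_5$ and $E_6$. All objects and functors used are defined over $\R$, which gives the assertions about conjugation.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{teo:fano}(2)]
We check the hypotheses of Proposition \ref{prop:criterion} for the decomposition of Lemma \ref{lemma:complement}, with $s=4$. By Lemma \ref{lemma:conjugation}, complex conjugation $\gamma$ is a symmetry. It preserves $\CC$ and fixes the six exceptional objects.

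In particular, conjugation acts trivially on $\Knum(S)$. Let $\tau$ be an Arcara--Bertram stability condition on $S$ \cite{AB13}; it has the support property by \cite[\S 6]{MS17}. Its central charge is numerical, and its heart is the tilt of the category of coherent sheaves at a torsion pair defined by slopes. Hence $\gamma$ fixes $\tau$.

Let $P \in \A$ correspond under \eqref{eq:equivalence} to the point module of Lemma \ref{lemma:cliffordpoint}. By Lemma \ref{lemma:point}, it is $3$-spherical in $\A$, and $\RHom(S_{-2},P)=\C$. The objects $P$ and $\gamma P$ correspond to non-isomorphic simple objects of $\qgr A$, so $\Ext^{\leq 0}(P, \gamma P)=0$. Proposition \ref{prop:criterion}(2) now shows that $\Stab(M)$ is disconnected.
\end{proof}

\end{document}
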